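\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\epsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Xe}{\check X_\eps}
\newcommand{\Osf}{\Omega_{\mathrm{sf}}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\addtocounter{secnumdepth}{-2}

\title{Complex compactifications of dual torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the complex reconstruction problem for compact oriented integral affine manifolds with \textit{standard} singularities, in every dimension. Outside a small neighborhood of the discriminant, the semi-flat complex structure on the dual torus bundle has an exponentially small deformation which extends to a compact complex manifold with trivial canonical bundle. We need no polarization, no polyhedral decomposition and no rationality of the affine structure, and the manifolds obtained need not be K\"ahler. In dimension three this gives a complex SYZ mirror to each of the symplectic manifolds that Casta\~no-Bernard and Matessi build over an oriented base.
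\end{abstract}

\tableofcontents

\section{Introduction.}

An integral affine manifold $B_0$ carries dual lattices $\Lambda\subset T^*B_0$ and $\check\Lambda\subset TB_0$. It is therefore the base of two dual torus bundles,
\[
X(B_0)=T^*B_0/\Lambda,\qquad \Xe(B_0)=TB_0/2\pi\eps\check\Lambda .
\]
The first is symplectic and its fibres are Lagrangian. The second is a complex manifold: affine coordinates $b_j$ give holomorphic coordinates $z_j=\exp((b_j+i\dot b_j)/\eps)$. When $B_0$ is oriented, $\Xe(B_0)$ has the \textit{semi-flat} volume form $\Osf=d\log z_1\wedge\dots\wedge d\log z_n$. This is the simplest instance of the duality of Strominger, Yau and Zaslow \cite{SYZ}. In the interesting examples $B_0=B-\Delta$, where $B$ is compact and the affine structure is singular along a set $\Delta$ of codimension two. The \textit{reconstruction problem} asks one to compactify the two bundles over $\Delta$.

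\medskip
Casta\~no-Bernard and Matessi \cite{CBM} solved the symplectic half of this problem in dimension three, building on the topological compactifications of Gross \cite{TMS}. Their only input is an affine structure with simple singularities. The complex half is of a different nature, because the semi-flat structure does not extend across $\Delta$ and has to be deformed first. Fukaya \cite{Fuk} proposed to find the deformation by solving the Maurer-Cartan equation for small $\eps$; see also the survey \cite{Gr}. The question we study is the following. Does the affine structure alone produce a compact complex manifold, as it produces a compact symplectic one?

\medskip
The existing solutions either leave complex analysis or use more data. Kontsevich and Soibelman \cite{KS} construct non-Archimedean K3 surfaces. Groman \cite{Grom} has recently obtained non-Archimedean mirrors in higher dimensions from Floer theory, under hypotheses on the Lagrangian fibration. Gross and Siebert \cite{GS} work in all dimensions, starting from an integral polyhedral decomposition of $B$ and a polarization, and Ruddat and Siebert \cite{RS} show that their families are analytic. The smoothing theorems of Chan, Leung and Ma \cite{CLM1} and of Felten, Filip and Ruddat \cite{FFR} avoid the order by order gluing, and the latter does not need projectivity. Both start from a degenerate variety, which is obtained from a polyhedral decomposition. In this setting a version of Fukaya's conjecture over formal power series is proved in \cite{CLM2}. Direct analytic gluing constructions are known for surfaces \cite{GW,DY}.

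\medskip
We answer the question affirmatively for \textit{standard singularities} (Definition \ref{def:standard}). These are modeled on the unimodular case of the simple singularities of Gross and Siebert (cf.\ \cite{RZ}), and the discriminant is allowed to bend. Write $\iota:B_0\to B$ for the inclusion. We prove (cf.\ Theorem \ref{thm:main}):

\medskip
\noindent\textbf{Theorem.} Let $(B,\Delta,\mathscr A)$ be a compact oriented integral affine manifold of dimension $n\geq2$ with standard singularities, and let $K\subset B_0$ be compact. For all small $\eps$ there are a compact complex manifold $\Xe$, a nowhere vanishing holomorphic $n$-form $\Omega_\eps$ on it, and a continuous map $\pi:\Xe\to B$ such that
\begin{itemize}
\item[(i)] over $K$ the map $\pi$ is the torus bundle $\Xe(B_0)$, and $\Omega_\eps-\Osf$ is $O(e^{-c/\eps})$ with all its derivatives;
\item[(ii)] near each point of $\Delta$, the pair $(\Xe,\Omega_\eps)$ is equally close to a product of copies of $\C^*$ and of hypersurfaces $x_0\cdots x_k=1+y_1+\dots+y_l$;
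\item[(iii)] $h^{0,q}(\Xe)=b_q(B)$ and $h^{1,q}(\Xe)=\dim H^q(B,\iota_*\Lambda\otimes\C)$. If $n=3$, the Fr\"olicher spectral sequence degenerates at $E_1$.
\end{itemize}

\medskip
In dimension three the theorem applies to every oriented base allowed in \cite{CBM}. Each of these is thus the base of a dual pair, with a closed symplectic manifold on one side and a compact complex manifold on the other, and the Hodge numbers are the ones predicted by Mirror Symmetry (Corollary \ref{cor:mirror}). Non-K\"ahler manifolds do occur (Example \ref{ex:nonkahler}). We do not prove that $\Xe$ is K\"ahler when $B$ is polarized, and we do not identify the correction with counts of discs.

\medskip
The proof uses no scattering diagram. The local models glue to an almost complex manifold whose volume form is closed up to an exponentially small error. To remove the error one has to invert $\dbar$ with a loss which is only polynomial in $1/\eps$, and one has to show that the obstruction vanishes. We do both by considering families of forms of polynomial growth in $1/\eps$, modulo those which decay faster than any power. These form fine sheaves on $B$. The main point is that the Dolbeault complexes of functions and of $1$-forms become resolutions of the constant sheaf and of $\iota_*\Lambda$, even along $\Delta$. It follows that the classes which detect the obstruction are represented by closed forms. The error is exact, so it pairs trivially with them.

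\medskip
Several ideas come from elsewhere. The quotient of moderate by negligible families is Colombeau's \cite{Col}. We describe complex structures by closed decomposable forms, following Hitchin \cite{Hit} and Goto \cite{Goto}. The use of exactness to kill obstructions goes back to Tian and Todorov \cite{Tian,Tod}. Our sheaf computation is an analytic counterpart of the computation of logarithmic Hodge groups in \cite{GS2}.

\medskip
In \S\ref{sec:affine} we define standard singularities and compare them with those of \cite{CBM}. In \S\ref{sec:models} we describe the complex models and glue them. The local $\dbar$-lemma is proved in \S\ref{sec:local}, and in \S\ref{sec:global} we deduce the estimate on the total space. In \S\ref{sec:compact} we solve the nonlinear equation and compute the Hodge numbers.

\section{Affine manifolds with singularities.}\label{sec:affine}

As in \cite{CBM}, an integral affine structure has changes of coordinates in $\R^n\rtimes \mathrm{Gl}(n,\Z)$, with no condition on the translations. A germ of a continuous function on $B$ will be called \textit{affine} if it is integral affine away from $\Delta$.

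\begin{ex}[The models]\label{ex:model}
Choose integers $k_s,l_s\geq1$ for $1\leq s\leq r$, where $r\geq 0$, and an integer $d\geq\sum l_s$. Among the coordinates $v=(v_1,\dots,v_d)$ of $\R^d$ choose distinct ones $\eta_{s,j}$, $1\leq j\leq l_s$. Put
\[
\eta_{s,0}=0,\qquad \psi_s=\max_{0\leq j\leq l_s}\eta_{s,j}.
\]
Let $\tau_{s,i}$, $0\leq i\leq k_s$, be Lipschitz functions of $v$ vanishing at the origin. With further coordinates $\xi_{s,i}$, $0\leq i\leq k_s$, define
\[
\mathsf B=\Big\{(\xi,v)\ \Big|\ \sum_i\xi_{s,i}=\psi_s(v)\ \text{for all }s\Big\}.
\]
Dropping each $\xi_{s,0}$ identifies $\mathsf B$ with $\R^n$, where $n=d+\sum k_s$.

For $b\in\mathsf B$, let $I_s(b)$ be the set of $i$ minimizing $\xi_{s,i}-\tau_{s,i}$, and let $J_s(b)$ be the set of $j$ maximizing $\eta_{s,j}$. The factor $s$ is \textit{singular} at $b$ if both sets have at least two elements. The discriminant $\Delta$ consists of the points where some factor is singular. Near $b\notin\Delta$ we get affine coordinates by dropping, for each $s$, one $\xi_{s,i}$ with $i\in I_s(b)$. When there is a choice, $\psi_s$ is linear near $b$, so the choice does not matter.
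\end{ex}

Define $E_{s,i}=\{b\mid i\in I_s(b),\ |J_s(b)|\geq2\}$.

\begin{lem}\label{lem:affine}
The function $\xi_{s,i}$ is affine at $b$ if and only if $b\notin E_{s,i}$. These functions, the $v_k$ and the real constants generate the group of affine germs at $b$.
\end{lem}

\begin{proof}
The set $E_{s,i}-\Delta$ is dense in $E_{s,i}$, and near its points $\xi_{s,i}$ is $\psi_s$ plus an affine function. This gives the first statement. Now choose $i_s\in I_s(b)$. In an adjacent chamber where all the $\psi_s$ are linear, write a given affine germ as an integral combination of the coordinates plus a constant. We may assume that the coefficients $a_{s,i}$ of the $\xi_{s,i}$ satisfy $a_{s,i_s}=0$. Suppose $s$ is singular at $b$ and $i\in I_s(b)$. The continuations into a neighboring chamber through $E_{s,i_s}$ and through $E_{s,i}$ differ by $\pm a_{s,i}(\eta_{s,j}-\eta_{s,j'})$. Hence $a_{s,i}=0$, and only functions which are affine at $b$ occur.
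\end{proof}

Let $\mathcal P_b$ be the monoid of germs at $b$ generated by the affine germs and by the $\xi_{s,i}$ with $s$ singular at $b$ and $i\in I_s(b)$.

\begin{defi}\label{def:standard}
An integral affine manifold $(B,\Delta,\mathscr A)$ has \textit{standard singularities} if it is equipped with charts such that
\begin{itemize}
\item[(i)] each chart is an integral affine isomorphism of an open set with a neighborhood of the origin in one of the models $\mathsf B$;
\item[(ii)] every point is the centre of a chart, i.e.\ is sent by it to the origin;
\item[(iii)] any two charts containing a point $b$ define the same monoid $\mathcal P_b$.
\end{itemize}
\end{defi}

In dimensions two and three a singular point has $r=1$, and we omit $s$.

\begin{ex}[The node and the edge]
The model with $k=l=d=1$ is the node of \cite{CBM}. Taking $d=2$, and $\tau_0=-\tau_1$ a function of the second coordinate, gives a possibly curved edge.
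\end{ex}

\begin{ex}[Positive vertex]
Take $k=1$ and $l=d=2$. Given a function $\tau(v)$, put $\tau_0=\tau$ and $\tau_1=\psi-\tau$. Then $\Delta$ is the graph $\xi_0=\tau$ over the corner locus of $\max(0,\eta_1,\eta_2)$. This is the positive vertex of \cite{CBM}, with curved legs.\footnote{We read the signs in the vertex models of \cite{CBM} so that each leg is a copy of the edge model, as the definition of simplicity there requires.}
\end{ex}

\begin{ex}[Negative vertex]\label{ex:neg}
Take $k=2$, $l=d=1$ and $\tau_i=0$. Then $\Delta$ consists of three rays in the plane $\eta=0$, spanned in the coordinates $\xi$ by
\[
(2,-1,-1),\qquad(-1,2,-1),\qquad(-1,-1,2).
\]
The straight negative vertex of \cite{CBM} is defined in the same way, with the last two vectors replaced by $(-1,1,0)$ and $(-1,0,1)$. For small $t>0$, move that vertex to $(-2t,t,t)$ and join it by segments to the points $0$, $(-3t,3t,0)$ and $(-3t,0,3t)$ of the old legs. The new vertex is our model. Each new leg is a Lipschitz graph over one of the $\xi_i$, so it is locally an edge model. The affine structure changes only in a small ball, and the pair $(B,\iota_*\Lambda)$ changes by a homeomorphism.
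\end{ex}

\begin{prop}\label{prop:simple}
A simple affine surface in the sense of \cite{CBM} has standard singularities. So has a simple affine $3$-manifold with straight negative vertices, after the modification in Example \ref{ex:neg}.
\end{prop}

\begin{proof}
Only (iii) remains to be checked. We may assume that each vertex lies in one chart, and at a regular point there is nothing to prove. At a node or an edge point, the monodromy determines up to sign a primitive affine germ $\eta$ vanishing on $\Delta$. The discriminant divides $\{\eta=0\}$ into two halves. Each of the two non-affine generators of $\mathcal P_b$ is affine away from one half, and along that half it is $\max(0,\eta)$ plus an affine function. This determines it up to an affine germ.
\end{proof}

\section{The local models.}\label{sec:models}

To the data of Example \ref{ex:model} we associate the space
\[
A=\prod_s\C^{k_s+1}\times(\C^*)^d .
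\]
Its coordinates $x_{s,i}$ and $u_k$ correspond to $\xi_{s,i}$ and $v_k$, and we write $y_{s,j}$ for the coordinate corresponding to $\eta_{s,j}$. Put $y_{s,0}=1$ and
\[
f_s=\sum_{j=0}^{l_s}y_{s,j},\qquad F_s=\prod_i x_{s,i}-f_s,\qquad Z=\{F_1=\dots=F_r=0\}.
\]
Let $\Omega_Z$ be the residue of $\bigwedge dx_{s,i}\wedge\bigwedge d\log u_k\big/\prod F_s$. If we eliminate one $x_{s,i}$ for each $s$, it is the product of the logarithmic differentials of the other coordinates, up to sign. We fix the sign by the orientation of the base.

\subsection{The projection.}

For $p\in A$ put $v_k=\eps\log|u_k|$ and $\xi_{s,i}=\eps\log|x_{s,i}|\in[-\infty,\infty)$. We raise the lowest coordinates until their sum reaches $\psi_s$. Explicitly,
\[
\hat\xi_{s,i}=\max(\xi_{s,i},\lambda_s+\tau_{s,i}),\qquad
\lambda_s=\min_{I\neq\emptyset}\frac1{|I|}\Big(\psi_s-\sum_{i\notin I}\xi_{s,i}-\sum_{i\in I}\tau_{s,i}\Big).
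\]
This is a Lipschitz function of $(\xi,\psi,\tau)$. It satisfies
\begin{itemize}
\item[(a)] $\hat\xi_{s,i}\geq\xi_{s,i}$, and $\sum_i\hat\xi_{s,i}$ equals $\hat\psi_s:=\max(\psi_s,\sum_i\xi_{s,i})$;
\item[(b)] if $\hat\xi_{s,i}>\xi_{s,i}$, then $i$ minimizes $\hat\xi_{s,i}-\tau_{s,i}$.
\end{itemize}
These properties determine $\hat\xi$. Indeed, omitting $s$, two distinct solutions would have $\hat\xi_i>\hat\xi_i'$ and $\hat\xi_j<\hat\xi_j'$ for some $i,j$. Then (b) gives $\hat\xi_i-\tau_i\leq\hat\xi_j-\tau_j<\hat\xi'_j-\tau_j\leq\hat\xi'_i-\tau_i$, which is absurd. In particular, a coordinate which is strictly raised can be replaced by any number $\leq\hat\xi_{s,i}$ without changing $\hat\xi$.

Set $\hat\pi(p)=(\hat\xi,v)$. On $Z$ we have $\hat\psi_s=\psi_s+O(\eps)$. Subtracting the excess from $\hat\xi_{s,0}$ gives a proper continuous map $\pi_Z:Z\to\mathsf B$.

Put $r_{s,i}=e^{\hat\xi_{s,i}/\eps}$. The \textit{normalized coordinates} at $p$ are
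\[
\tilde x_{s,i}=x_{s,i}/r_{s,i}(p),\qquad \tilde u_k=u_k/|u_k(p)| .
\]
We also put $\tilde F_s=e^{-\hat\psi_s(p)/\eps}F_s$. A \textit{unit polydisc} is the polydisc about some $p$, in these coordinates, of a small fixed radius $\rho$.

\begin{defi}
Consider manifolds depending on $\eps$ and covered by distinguished \textit{unit charts}, whose transition maps are uniformly bounded in every $C^k$. A family of tensors is \textit{bounded}, \textit{moderate}, \textit{negligible} or \textit{exponentially small} if, for every $k$, its $C^k$ norm in the unit charts is respectively
\begin{gather*}
O(1),\qquad O(\eps^{-N})\text{ for some }N,\qquad O(\eps^N)\text{ for all }N,\\
\text{or}\quad O(e^{-c/\eps})\text{ with $c>0$ independent of $k$},
\end{gather*}
uniformly as $\eps\to0$. We use the same words for maps.
\end{defi}

\begin{lem}\label{lem:bounded}
If $\rho$ is small enough, the following hold.
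\begin{itemize}
\item[(i)] The map $\hat\pi$ varies by $O(\eps)$ on a unit polydisc. The preimage of a ball of radius $\eps$ is covered by a bounded number of unit polydiscs.
\item[(ii)] On a unit polydisc, those $\tilde F_s$ and $\tilde x_{s,i}$ which are not bounded away from zero are part of a holomorphic coordinate system, with uniform bounds. Thus $Z$ inherits unit charts, in which $\Omega_Z$ is bounded and bounded away from zero.
\item[(iii)] For $p\in Z$ we have $\hat\xi_{s,i}\leq\xi_{s,i}+\eps\log2$, unless $\pi_Z(p)$ is within $O(\eps)$ of $E_{s,i}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) On the polydisc about $p$, replace $\xi_{s,i}$ by $\max(\xi_{s,i},\hat\xi_{s,i}(p)-\eps)$. The new functions vary by $O(\rho\eps)$, hence so does the $\hat\xi$ computed from them. For small $\rho$, any coordinate which we have replaced is strictly raised, so the replacement has not changed $\hat\xi$. Over a ball of radius $\eps$, the normalized coordinates and the $\tilde u_k^{-1}$ are bounded. This gives the second statement.

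(ii) Different factors involve different variables, so we omit $s$. We have
\[
\tilde F=\prod_i\tilde x_i-\sum_jc_j\tilde y_j,\qquad 0<c_j\leq1,\quad\tilde y_0=1 .
\]
At the centre either $|\prod\tilde x_i|=1$ or $\max c_j=1$. Let $\kappa>0$ be small. If $|\prod\tilde x_i|\geq\kappa$, all the $\tilde x_i$ are bounded away from zero and $\tilde F$ can replace the coordinate $\tilde x_0$. If $c_j\geq\kappa$ for some $j\geq1$, it can replace $\tilde y_j$. Otherwise $c_0=1$ and $|\tilde F|\geq1-(l+1)\kappa$. Since $\prod r_i=e^{\hat\psi/\eps}$, the form $\Omega_Z$ is given by the same residue in normalized coordinates.

(iii) If one monomial of $f_s$ is at least $2l_s$ times each of the others in modulus, then $|f_s|\geq\frac12e^{\psi_s/\eps}$. Hence $\sum_i(\hat\xi_{s,i}-\xi_{s,i})\leq\eps\log2$. Otherwise $v$ is within $O(\eps)$ of the corner locus of $\psi_s$, and we apply (b).
\end{proof}

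\subsection{Changing the chart.}

Let $b$ lie in a chart with model $Z$. Write $P\in\mathcal P_b$ in terms of the generators as $P=c+\sum a_{s,i}\xi_{s,i}+\sum m_kv_k$, and define
\[
z^P=e^{c/\eps}\prod x_{s,i}^{a_{s,i}}\prod u_k^{m_k}
\]
over a neighborhood of $b$. If $P$ is affine, Lemma \ref{lem:bounded}(iii) gives $\eps\log|z^P|=P\circ\pi_Z+O(\eps)$. The only relations among the generators are $\sum_i\xi_{s,i}=\eta_{s,j}$, when $J_s(b)=\{j\}$. In that case $f_s/y_{s,j}-1$ is exponentially small. So $z^P$ is well defined up to a factor exponentially close to $1$.

Given two charts containing $b$, with models $Z$ and $Z'$, a \textit{matching at $b$} is a family of diffeomorphisms $\Phi$ between open subsets of $Z$ and $Z'$, containing the preimages of a fixed neighborhood of $b$, such that
\begin{itemize}
\item $\Phi$ and $\Phi^{-1}$ are bounded, and $\pi_{Z'}\circ\Phi=\pi_Z+O(\eps)$;
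\item $\Phi^*\Omega_{Z'}-\Omega_Z$ is exponentially small;
\item $e^{-P\circ\pi_Z/\eps}(\Phi^*z^P-z^P)$ is exponentially small for each $P\in\mathcal P_b$.
\end{itemize}
Here and below, a weight such as $e^{-P\circ\pi_Z/\eps}$ is treated as a constant on each unit chart.

\begin{lem}\label{lem:matching}
A matching at $b$ exists and is unique up to an exponentially small error. It is also a matching at all points near $b$.
\end{lem}

\begin{proof}
We may assume that the second chart is centred at $b$. Its coordinates $\xi',v'$ form a basis of $\mathcal P_b$ modulo constants: the $v'$ freely generate the invertible part, and the $\xi'$ freely generate the quotient by it. In the first chart, drop one $\xi_{s,i}$ with $i\in I_s(b)$ from each factor which is not singular at $b$. By Lemma \ref{lem:affine} the remaining coordinates form another such basis. Hence the non-affine generators correspond, up to adding affine germs. The coordinates of the two charts are piecewise linear functions of each other, so distances in them are comparable.

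A sum of distinct non-affine generators is a function of the affine germs exactly when it consists of whole factors. So the singular factors correspond as well. For such a factor,
\[
\sum_{i\in I_s(b)}\xi_{s,i}=\max_{j\in J_s(b)}P_j,\qquad P_j=\eta_{s,j}-\sum_{i\notin I_s(b)}\xi_{s,i}.
\]
Comparing affine pieces, we see that the $P_j$ with $j\in J_s(b)$ are the $\eta'_{s,j}$, up to adding one affine germ.

Now eliminate the dropped variables from $Z$, and make the monomial change of variables $x'=z^{\xi'}$, $u'=z^{v'}$. It identifies $Z$, over a neighborhood of $b$, with part of
\[
Z''=\{F'_s=e_s\}\subset A' .
\]
Here $e_s$ is a sum of monomials $z^Q$, with $Q$ affine and $Q(b)<0$, coming from the indices $j\notin J_s(b)$. A monomial change preserves the logarithmic volume form up to sign. So $\Omega_Z$ becomes the residue form of $Z''$, the sign being fixed by the orientation.

Let $p\in Z$ correspond to $p'\in Z''$ and put $b_1=\pi_Z(p)$. We claim that $\hat\pi'(p')=b_1+O(\eps)$. This is clear for the coordinates $v'$. Moreover
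\[
\eps\log|x'_{s,i}|\leq\xi'_{s,i}(b_1)+O(\eps).
\]
By Lemma \ref{lem:bounded}(iii), equality holds up to $O(\eps)$ unless $b_1$ is $O(\eps)$-close to the set where $\xi'_{s,i}$ is not affine. That set is $E'_{s,i}$, so in this case $i$ minimizes $\xi'_{s,i}-\tau'_{s,i}$ at $b_1$ up to $O(\eps)$. Thus $b_1$ satisfies (a) and (b) exactly for data differing by $O(\eps)$ from those of $p'$. The claim follows from the Lipschitz dependence on the data. The same reasoning shows that every point of $Z''$ lying over a small neighborhood of $b$ comes from a point of $Z$ lying near $b$.

By the claim, the change of variables and its inverse are bounded in normalized coordinates. The normalized $e_s$ are exponentially small near $b$. By Lemma \ref{lem:bounded}(ii), $Z''$ is an exponentially small normal graph over $Z'$. Projecting it onto $Z'$ gives $\Phi$.

Uniqueness holds because $x'$ and $u'$ are among the $z^P$. Finally, for $b'$ near $b$, the monoid $\mathcal P_{b'}$ is generated by those elements of $\mathcal P_b$ which lie in it, together with the negatives of those which are affine at $b'$. This gives the last statement.
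\end{proof}

The bundle $\Xe(B_0)$ is locally the model with $r=0$, and its transition maps are matchings.

\subsection{Gluing the models.}

A complex $n$-form $\Omega$ on a $2n$-manifold is \textit{decomposable} if it is locally a product of $1$-forms. If also $\Omega\wedge\bar\Omega\neq0$, it defines an almost complex structure for which it has type $(n,0)$. When $d\Omega=0$, this structure is integrable and $\Omega$ is holomorphic.

\begin{prop}\label{prop:glue}
Let $B$ be compact and oriented, with standard singularities, and let $K\subset B_0$ be compact. For small $\eps$ there are a closed manifold $\Xe$ with unit charts, a continuous map $\pi:\Xe\to B$ and a decomposable form $\Omega^0$ with the following properties.
\begin{itemize}
\item[(i)] Over $K$ they are $\Xe(B_0)$, its projection and $\Osf$.
\item[(ii)] Over a neighborhood of any $b\in B$, the manifold is identified with the model $Z$ centred at $b$, by a bounded diffeomorphism with bounded inverse. Under it, $\pi=\pi_Z+O(\eps)$ and $\Omega^0-\Omega_Z$ is exponentially small. Any two such identifications differ by matchings.
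\end{itemize}
In particular $d\Omega^0$ is exponentially small, and $\Xe$ is covered by $O(\eps^{-n})$ unit charts.
\end{prop}

\begin{proof}
By Lemma \ref{lem:bounded}(i), continuous functions on the base can be pulled back and smoothed in unit charts. So bounded partitions of unity exist, subordinate to any finite cover of the base.

Cover $B$ by compact sets $K_0,\dots,K_m$. Here $K_0\subset B_0$ is a neighborhood of $K$, and each other $K_a$ is disjoint from $K$ and lies in a chart, with model $Z_a$. Start with $\Xe(B_0)$ over a neighborhood of $K_0$. Suppose that a manifold $X'$, with its projection and its identifications, has been constructed over a neighborhood of $K'=K_0\cup\dots\cup K_{a-1}$.

Near $K'\cap K_a$, Lemma \ref{lem:matching} gives finitely many local maps $Z_a\to X'$, which agree up to exponentially small errors. Average them with a bounded partition of unity, using the centre of mass of a bounded metric. The resulting map $\Phi$ is exponentially close to each of them. Two points with the same image have nearby projections, so they lie in the domain of one local map. Hence $\Phi$ is an open embedding, and its image contains everything over a smaller neighborhood $N$ of $K'\cap K_a$.

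Choose neighborhoods $N'\supset K'$ and $N_a\supset K_a$ whose closures meet inside $N$. Glue $X'|_{N'}$ to $Z_a|_{N_a}$ along $\Phi$. The graph of the gluing map is closed in the product, so the result is a Hausdorff manifold. The two projections differ by $O(\eps)$, and we interpolate between them linearly in the chart. The new projection is proper over a smaller neighborhood of $K'\cup K_a$, and nothing has changed near $K$. After $m$ steps we obtain $\Xe$ and $\pi$.

Finally, patch the local volume forms with a bounded partition of unity. The sum is exponentially close to a decomposable form. Let $\Omega^0$ be the nearest one at each point.
\end{proof}

\section{The local cohomology.}\label{sec:local}

Fix a sequence of values of $\eps$ tending to zero. Let $\K$ be the ring of moderate sequences of complex numbers modulo negligible ones. In this section we work in a single model, near the origin of its base.

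Let $M\subset A$ be defined by the vanishing of some of the $F_s$ and some of the $x_{s,i}$. Let $h$ be a sum of some of the functions $\hat\xi_{s,i}$. Consider families of $(0,q)$-forms $\alpha$ on $M\cap\hat\pi^{-1}(N)$, where $N$ is a neighborhood of the origin independent of $\eps$, and pass to the limit over $N$. We write $C^q(M,h)$ for the space of such germs with $e^{h/\eps}\alpha$ moderate, modulo those with $e^{h/\eps}\alpha$ negligible. With $\dbar$ these spaces form a complex $C(M,h)$.

\subsection{Restriction to hypersurfaces.}

We will use the following principle twice.

\begin{lem}\label{lem:cech}
Consider the total complex of a finite sequence of Dolbeault complexes, joined by local maps, with norms for which multiplication by bounded functions is bounded. Suppose that a cocycle on a polydisc of any fixed radius $\leq\rho$ has a primitive on a smaller concentric polydisc, of radius independent of $\eps$ and of the centre. Suppose that each $C^k$ norm of the primitive is uniformly bounded by a power of $1/\eps$ times some $C^{k'}$ norm of the cocycle. Then the complex of moderate germs modulo negligible ones is acyclic.
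\end{lem}

\begin{proof}
This is the \v Cech argument for fine sheaves, carried out on polydiscs. Take a cover of bounded multiplicity by polydiscs of sufficiently small fixed radius. Given a cocycle $\alpha$, choose primitives $\alpha_a$ near each member of the cover, then primitives $\alpha_{ab}$ of $\alpha_b-\alpha_a$, and so on. Each is defined on a polydisc containing the members concerned. The degree drops at each step, so the number of steps is bounded. Going back with a bounded partition of unity gives a global primitive. The domain has shrunk by $O(\eps)$ in the base, and only powers of $\eps$ have been lost. Thus the moderate germs and the negligible germs both form acyclic complexes, and so does their quotient.
\end{proof}

\begin{lem}\label{lem:restrict}
Let $G$ be one of the functions $F_s$, $x_{s,i}$ not used in the definition of $M$. Put $h_G=\hat\psi_s$ or $h_G=\hat\xi_{s,i}$ accordingly, and let $S=M\cap\{G=0\}$. Then the restriction $C(M,h)\to C(S,h)$ is a quasi-isomorphism if and only if $C(M,h+h_G)$ is acyclic.
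\end{lem}

\begin{proof}
It suffices to show that the total complex of
\[
C(M,h+h_G)\xrightarrow{\ G\ }C(M,h)\longrightarrow C(S,h)
\]
is acyclic. By Lemma \ref{lem:bounded}(ii), on a unit polydisc $e^{-h_G/\eps}G$ is either a coordinate or bounded away from zero. The Dolbeault-Grothendieck lemma reduces local exactness to the exactness of $0\to\mathcal O\to\mathcal O\to\mathcal O_S\to0$. All the operations are linear and satisfy uniform estimates after shrinking. So Lemma \ref{lem:cech} applies.
\end{proof}

\subsection{The ambient space.}

\begin{lem}\label{lem:ambient}
Let $M$ be defined by the vanishing of some of the $x_{s,i}$ only. Let $h=\sum_{s\in\Sigma}\hat\psi_s$ for a set $\Sigma$ of factors. If $\Sigma$ is empty, the cohomology of $C(M,h)$ consists of the constants $\K$ in degree zero. Otherwise $C(M,h)$ is acyclic.
\end{lem}

\begin{proof}
We first change the norms, so that each variable is measured independently of the others. Define $C'$ like $C(M,h)$, with the same weight and the same domains, but normalize $x_{s,i}$ by $r'_{s,i}=|x_{s,i}|+e^{-1/\eps}$. Near the origin $r'_{s,i}\leq2r_{s,i}$, so there is a natural map $C(M,h)\to C'$.

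The Cauchy transform $Ta(y)=\frac1\pi\int\frac{a(\zeta)}{y-\zeta}\,dA(\zeta)$ solves $\partial Ta/\partial\bar y=a$. Let $R$ be large, let $a$ be supported in $|\zeta|\leq R$, and let $1\leq\sigma\leq R$. Splitting the integral at $|\zeta|=|y|/2$, $2|y|$ and $\sigma$ gives
\begin{align}
|a|\leq\frac1{|\zeta|+R^{-1}}&\ \Longrightarrow\ |Ta(y)|\leq C\log R&&(|y|\leq R),\label{eq:c1}\\
|a|\leq\frac1{|\zeta|(|\zeta|+\sigma)}&\ \Longrightarrow\ |Ta(y)|\leq\frac{C\log R}{|y|+\sigma}&&(R^{-1}\leq|y|\leq R).\label{eq:c2}
\end{align}
Derivatives in $y$ are controlled by interior regularity, and derivatives in the other variables commute with $T$.

Take $R=e^{1/\eps}$ in \eqref{eq:c1}. It shows that the Dolbeault-Grothendieck induction, on a product of discs and annuli, loses only powers of $\eps$ in the new norms. Apply this on an old unit polydisc. There the weight is essentially constant, and on holomorphic functions the old and new norms are equivalent after shrinking. So the cone of $C(M,h)\to C'$ satisfies the hypothesis of Lemma \ref{lem:cech}. It remains to compute the cohomology of $C'$.

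Consider boxes of the form
\[
|x_{s,i}|<e^{\delta_{s,i}/\eps},\qquad e^{-\delta_k/\eps}<|u_k|<e^{\delta_k/\eps}.
\]
Each box contains $\hat\pi^{-1}(N)$ for some $N$. Conversely, if all the $\delta$'s are small, the box lies over a small neighborhood of the origin. Indeed, taking $I$ to be the full index set bounds $\lambda_s$, hence $\hat\xi_{s,i}$, from above, and $\sum_i\hat\xi_{s,i}\geq0$ gives the lower bounds. So we may compute on boxes, with any ratios of the $\delta$'s.

Suppose $\Sigma$ is empty. By \eqref{eq:c1}, both the moderate and the negligible germs are exact in positive degree. By the Cauchy estimates, a moderate holomorphic function on a box differs from its constant Laurent coefficient by a function which is negligible on a smaller box. This proves the first statement.

Suppose $s\in\Sigma$ and put $y=y_{s,1}$. Then $e^{\hat\psi_s/\eps}$ is comparable to $|y|+\sigma$, where
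\[
\sigma=1+\Big|\prod_ix_{s,i}\Big|+\sum_{j\geq2}|y_{s,j}| .
\]
The other terms of $h$ do not depend on $y$. Choose a box on which $R^{-1}<|y|<R$ with $R=e^{\delta/\eps}$, and on which $\sigma\leq R^{1/2}$.

Let $\alpha$ represent a cocycle. Cut off near the two boundary circles and apply \eqref{eq:c2} to the terms containing $d\bar y$. After subtracting a coboundary, $\alpha$ does not contain $d\bar y$. Then $\partial\alpha/\partial\bar y$ is negligible. Applying \eqref{eq:c2} once more, we change $\alpha$ by a negligible form so that its coefficients are holomorphic in $y$. For such a coefficient $a$, Cauchy's formula on the annulus gives
\[
(|y|+\sigma)|a(y)|\leq CR^{-1/2}\sup_\zeta\,(|\zeta|+\sigma)|a(\zeta)|\qquad(R^{-1/2}\leq|y|\leq R^{1/2}).
\]
The same holds for its derivatives. Hence $\alpha$ is negligible on a smaller box.
\end{proof}

\subsection{Functions and one-forms.}

\begin{prop}\label{prop:local}
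Consider germs at the origin of moderate forms on $Z$, modulo negligible ones. For $p=0,1$, the Dolbeault complex of $(p,\bullet)$-forms has cohomology only in degree zero. It is $\K$ for $p=0$, and $\bigoplus_k\K\,d\log u_k$ for $p=1$.
\end{prop}

\begin{proof}
Start from Lemma \ref{lem:ambient} and impose the equations $F_s=0$ one at a time. By Lemma \ref{lem:restrict}, its conclusion persists for every set $\Sigma$ of factors whose equations have not yet been imposed. So, for every set $J$ of indices $(s,i)$, the complex $C(Z_J,0)$ has cohomology $\K$, where $Z_J=Z\cap\{x_{s,i}=0,\ (s,i)\in J\}$. The case $J=\emptyset$ is the statement for $p=0$.

Next put $h_I=\sum_{(s,i)\in I}\hat\xi_{s,i}$. We claim that $C(Z_J,h_I)$ is acyclic when $I$ is non-empty and disjoint from $J$. Write $I=I'\cup\{e\}$ with $e\notin I'$, and consider
\[
C(Z_J,h_{I'})\longrightarrow C(Z_{J\cup\{e\}},h_{I'}).
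\]
If $I'$ is empty, both sides have the constants as their cohomology. Otherwise both are acyclic, by induction on $|I|$. In either case the map is a quasi-isomorphism, and the claim follows from Lemma \ref{lem:restrict}.

Finally, the conormal sequence of $Z$ is
\[
0\to\bigoplus_s\mathcal O\,dF_s\to\bigoplus_{s,i}\mathcal O\,dx_{s,i}\oplus\bigoplus_k\mathcal O\,d\log u_k\to\Omega^1_Z\to0 .
\]
It has a bounded smooth splitting by Lemma \ref{lem:bounded}(ii), so it gives a short exact sequence of complexes. The summands $\mathcal O\,dF_s$ and $\mathcal O\,dx_{s,i}$ give $C(Z,\hat\psi_s)$ and $C(Z,\hat\xi_{s,i})$, which are acyclic by the claim. Each remaining summand gives $C(Z,0)$.
\end{proof}

\section{Estimates on the total space.}\label{sec:global}

Let $\Xe$ be as in Proposition \ref{prop:glue}. In this section $\Omega^0$ may be replaced by any decomposable form exponentially close to it. We use its almost complex structure and a bounded Hermitian metric. The geometry is bounded, so the Sobolev and elliptic estimates hold uniformly in $\eps$, and the volume is $O(\eps^{-n})$. Let $F^p$ denote the forms whose components have type $(p',q)$ with $p'\geq p$. The components of $d$ of bidegrees $(2,-1)$ and $(-1,2)$ are exponentially small tensors.

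\subsection{Closed representatives.}

Again fix a sequence of values of $\eps$. For $N\subset B$ open, consider the families of forms on $\pi^{-1}(N)$ which are moderate, respectively negligible, over each compact subset of $N$. They define two fine sheaves on $B$. Let $\mathcal A^\bullet$ be the quotient. It is a complex of fine sheaves, and its global sections are the moderate forms on $\Xe$ modulo the negligible ones. Each $F^p\mathcal A^\bullet$ is a subcomplex. Put $\mathcal C_p=\mathcal A^\bullet/F^p\mathcal A^\bullet$.

\begin{prop}\label{prop:closed}
For $p=1,2$, every cohomology class of $\mathcal C_p(B)$ is represented by a family of moderate forms which are closed, and not only closed modulo negligible forms. The $\K$-modules $H^k(\mathcal C_p(B))$ are free. Their ranks are $b_k(B)$ for $p=1$, and
\[
b_k(B)+\dim H^{k-1}(B,\iota_*\Lambda\otimes\C)\qquad\text{for }p=2 .
\]
\end{prop}

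\begin{proof}
The stalks can be computed in the centred models. By Proposition \ref{prop:local}, $\mathcal C_1$ is a resolution of the constant sheaf $\K$. The cohomology sheaves of $\mathcal C_2$ are $\K$ in degree $0$ and $\iota_*\Lambda\otimes\K$ in degree $1$. The latter identification sends $dP$ to $d\log z^P$, for $P$ affine. It is well defined by Lemma \ref{lem:matching}, and it is bijective on stalks by Lemma \ref{lem:affine}. So we have $H^k(\mathcal C_1(B))=H^k(B,\K)$ and an exact sequence
\begin{equation}\label{eq:seq}
\cdots\to H^k(B,\K)\to H^k(\mathcal C_2(B))\to H^{k-1}(B,\iota_*\Lambda\otimes\K)\to\cdots .
\end{equation}
Since $B$ is compact and $\K$ is torsion-free, cohomology commutes with tensoring by $\K$. The sheaves $\Z$ and $\iota_*\Lambda$ are constructible, so their cohomology has finite rank.

A \v Cech cocycle of constants on $B$ gives a closed moderate form, by the usual formula with a bounded partition of unity. This settles the case $p=1$ and accounts for the image of $H^k(B,\K)$ in \eqref{eq:seq}.

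Now let $(m_{a_0\dots a_q})$ be a \v Cech cocycle of $\iota_*\Lambda$ on a finite cover, where $q=k-1$. If locally $m=dP$, the function $z^P/|z^P|$ does not depend on the constant in $P$. It is therefore determined by $m$ up to a negligible error. Shrink the cover and patch these functions, to get moderate circle-valued functions $\theta_{a_0\dots a_q}$. Their multiplicative coboundary is $e^{ig}$, with $g$ real and negligible. The coboundary of $g$ is negligible and takes values in $2\pi\Z$, so it vanishes for small $\eps$. Using a partition of unity, $g$ is the coboundary of a negligible cochain $g'$. After replacing $\theta$ by $\theta e^{-ig'}$, we have an exact cocycle.

The closed $1$-forms $\theta^{-1}d\theta$ then form a \v Cech cocycle, which gives a closed moderate $k$-form on $\Xe$. Locally,
\[
\theta^{-1}d\theta=d\log z^P-d\log|z^P|
\]
up to a negligible form, and $\log|z^P|$ is moderate. So this $k$-form maps to $\pm[m]$ in \eqref{eq:seq}. It follows that \eqref{eq:seq} breaks into short exact sequences, and that the classes of closed forms generate $H^k(\mathcal C_2(B))$.
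\end{proof}

\subsection{The small eigenvalues.}

Let $E^k$ be the space of $k$-forms in $F^{n-1}$, and let $\mathsf P$ be the orthogonal projection onto it. Put
\[
D=\mathsf Pd:E^k\to E^{k+1},\qquad\Box=DD^*+D^*D .
\]
The symbol sequence of $D$ is an extension of two Dolbeault symbol sequences, so $\Box$ is uniformly elliptic. The operator $D^2=-\mathsf Pd(1-\mathsf P)d$ has order one and exponentially small coefficients. We write $\|\cdot\|$ for the $L^2$ norm.

The following estimate says that the small eigenspaces are almost orthogonal to the exact forms which are close to $F^{n-1}$.

\begin{prop}\label{prop:estimate}
There is an $N$ such that the following holds for all small $\eps$. Let $e\in E^{n+1}$ be a linear combination of eigenforms of $\Box$ with eigenvalues at most $\eps^N$. Then, for every exact $(n+1)$-form $\gamma$,
\[
|\langle\gamma,e\rangle|\leq\big(\eps\|\gamma\|+\eps^{-N}\|\gamma-\mathsf P\gamma\|\big)\|e\| .
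\]
\end{prop}

\begin{proof}
Suppose not. Then for each integer $\nu$ the inequality with $N=\nu$ fails for some $\eps_\nu<1/\nu$, some $\gamma_\nu$ and some $e_\nu$ of norm one. We work along this sequence. The family $e$ is bounded in every Sobolev norm, and $\|D^*e\|^2\leq\eps_\nu^\nu$. By interpolation, $D^*e$ is negligible.

The form $\theta=*\bar e$ has type $(0,n-1)+(1,n-2)$. For $\alpha\in E^n$ we have
\[
\langle D\alpha,e\rangle=\int d\alpha\wedge\theta=\pm\int\alpha\wedge d\theta .
\]
So the components of $d\theta$ of types $(0,n)$ and $(1,n-1)$ are negligible. In other words, $\theta$ is a cocycle of $\mathcal C_2(B)$. By Proposition \ref{prop:closed},
\[
\theta=\zeta+\vartheta+\theta',
\]
where $\zeta$ is closed, $\vartheta\in F^2$ is moderate and $\theta'$ is negligible.

Now $\int\gamma\wedge\zeta=0$ by Stokes' theorem, and $\mathsf P\gamma\wedge\vartheta=0$ for reasons of type. Therefore
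\[
|\langle\gamma,e\rangle|\leq\|\gamma-\mathsf P\gamma\|\,\|\vartheta\|+\|\gamma\|\,\|\theta'\| .
\]
For large $\nu$ we have $\|\vartheta\|\leq\eps_\nu^{-\nu}$ and $\|\theta'\|\leq\eps_\nu$. This is a contradiction.
\end{proof}

\section{The compactification.}\label{sec:compact}

\subsection{The main theorem.}

\begin{thm}\label{thm:main}
Let $(B,\Delta,\mathscr A)$ be a compact oriented integral affine manifold of dimension $n\geq2$ with standard singularities, and let $K\subset B_0$ be compact. For all small $\eps$, the manifold $\Xe$ of Proposition \ref{prop:glue} has a complex structure and a nowhere vanishing holomorphic $n$-form $\Omega_\eps$ such that
\begin{itemize}
\item[(i)] $\Omega_\eps-\Osf$ is exponentially small over $K$;
\item[(ii)] $\Omega_\eps-\Omega_Z$ is exponentially small over a neighborhood of each point of $B$, where $Z$ is the model centred at that point;
\item[(iii)] $h^{0,q}(\Xe)=b_q(B)$ and $h^{1,q}(\Xe)=\dim H^q(B,\iota_*\Lambda\otimes\C)$. If $n=3$, the Fr\"olicher spectral sequence degenerates at $E_1$.
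\end{itemize}
\end{thm}

\begin{proof}[Proof of (i) and (ii)]
We look for a closed decomposable form exponentially close to $\Omega^0$. The decomposable forms near $\Omega^0$ are
\[
\Omega(\alpha)=\Omega^0+\alpha+Q(\alpha),\qquad\alpha\in E^n,
\]
where $Q$ is a pointwise map vanishing to second order at $0$. Put
\[
\gamma(\alpha)=d\Omega(\alpha),\qquad\beta(\alpha)=\mathsf P\gamma(\alpha)=\mathsf Pd\Omega^0+D\alpha+\mathsf PdQ(\alpha).
\]
The form $\gamma(\alpha)$ has type $(n,1)+(n-1,2)$ for the almost complex structure of $\Omega(\alpha)$. Hence $\gamma-\beta=L(\alpha)\beta$, where $L(\alpha)$ is a pointwise linear map depending smoothly on $\alpha$, with $L(0)=0$. It therefore suffices to solve $\beta(\alpha)=0$.

Fix an integer $t>n+1$. We use the Sobolev norms $\|\beta\|_t=\|(1+\Box)^{t/2}\beta\|$, which are uniformly equivalent to the usual ones. Choose $c>0$, independent of $t$, such that $\|d\Omega^0\|_t$ and the coefficients of $D^2$ are $O(e^{-c/\eps})$. With $N$ as in Proposition \ref{prop:estimate}, put
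\[
\delta=e^{-c/2\eps},\qquad\mu=\eps^{N+1},\qquad G=(\Box+\mu)^{-1}.
\]
The operator $G$ gains two derivatives, with norm at most $\mu^{-1}$.

Suppose $\alpha$ is smooth and $\|\alpha\|_{t+1}\leq\delta$. Write $\beta=\beta(\alpha)$ and $\gamma=\gamma(\alpha)$. Since $d\gamma=0$, we have $D\beta=-\mathsf Pd(\gamma-\beta)$. Therefore
\begin{equation}\label{eq:bianchi}
\|\gamma-\beta\|_t+\|D\beta\|_{t-1}\leq C\delta\|\beta\|_t .
\end{equation}
We claim that
\begin{equation}\label{eq:inverse}
\|\beta-DD^*G\beta\|_t\leq C\eps\|\beta\|_t .
\end{equation}
To see this, write $\beta-DD^*G\beta=D^*DG\beta+\mu G\beta$. For the first term use the identity
\[
DG=GD+G(D^*D^2-D^2D^*)G .
\]
Together with \eqref{eq:bianchi} it gives $\|D^*DG\beta\|_t\leq C\mu^{-2}\delta\|\beta\|_t$.

For the second term, let $\Pi$ be the spectral projection onto the eigenvalues at most $\eps^N$. Then
\[
\|\mu G(1-\Pi)\beta\|_t\leq\eps\|\beta\|_t,\qquad\|\mu G\Pi\beta\|_t\leq C\|\Pi\beta\| .
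\]
We have $\|\Pi\beta\|^2=\langle\gamma,\Pi\beta\rangle$, and $\gamma$ is exact. Proposition \ref{prop:estimate} and \eqref{eq:bianchi} give
\[
\|\Pi\beta\|\leq C(\eps+\eps^{-N}\delta)\|\beta\|_t .
\]
This proves \eqref{eq:inverse}.

Now define $\alpha_0=0$ and $\alpha_{j+1}=\alpha_j-D^*G\beta(\alpha_j)$. Then
\[
\|\alpha_{j+1}-\alpha_j\|_{t+1}\leq C\mu^{-1}\|\beta(\alpha_j)\|_t .
\]
As long as the iterates have norm at most $\delta$, the quadratic term and \eqref{eq:inverse} give
\[
\|\beta(\alpha_{j+1})\|_t\leq C(\eps+\mu^{-1}\delta)\|\beta(\alpha_j)\|_t\leq\tfrac12\|\beta(\alpha_j)\|_t
\]
for small $\eps$. Since $\|\beta(0)\|_t\leq C\delta^2$, the sum of the increments is at most $C\mu^{-1}\delta^2\leq\delta$. So the iterates do stay in this ball, and they converge to a solution $\alpha$ with $\|\alpha\|_{t+1}\leq\delta$.

The sequence $\alpha_j$ does not depend on $t$. Hence $\Omega(\alpha)$ is a closed decomposable form of class $C^{k(\eps)}$, with $k(\eps)\to\infty$, and it is exponentially close to $\Omega^0$. By the Newlander-Nirenberg theorem in finite regularity \cite{NW}, it defines a complex atlas which is $C^{k(\eps)}$-compatible with the given one. By Whitney's approximation theorem there is a diffeomorphism between the two smooth structures, arbitrarily $C^{k(\eps)}$-close to the identity. Pulling back by it gives the smooth form $\Omega_\eps$.
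\end{proof}

\begin{proof}[Proof of (iii)]
We apply \S\ref{sec:global} to $\Omega_\eps$. For $p=1,2$, the smooth forms modulo $F^p$ now form an elliptic complex $C_p$.

Its Laplacian has no negligible non-zero eigenvalues. Otherwise, along some sequence, there would be a coexact eigenform $e$ of norm one with negligible eigenvalue. It would be a cocycle of $\mathcal C_p(B)$. By Proposition \ref{prop:closed}, it would differ from a cocycle of $C_p$ by a negligible form. This is impossible, since $e$ is orthogonal to all cocycles. Thus the non-zero eigenvalues are bounded below by a power of $\eps$, and the Green operator preserves moderate and negligible families.

It follows that $H^k(\mathcal C_p(B))$ is the module of moderate harmonic families modulo negligible ones, along any sequence. Comparing ranks over the commutative ring $\K$, we find that $\dim H^k(C_p)$ is the number given in Proposition \ref{prop:closed}, for all small $\eps$. By the same proposition, the members of an orthonormal basis of harmonic forms differ negligibly from harmonic projections of closed forms. So
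\begin{equation}\label{eq:onto}
H^k(\Xe,\C)\longrightarrow H^k(C_p)\quad\text{is onto for }p=1,2 .
\end{equation}
In particular $H^k(C_2)\to H^k(C_1)$ is onto, and we have exact sequences
\[
0\to H^{k-1}(\Xe,\Omega^1)\to H^k(C_2)\to H^k(\Xe,\mathcal O)\to0 .
\]
This gives the Hodge numbers.

By \eqref{eq:onto}, the cohomology of $F^p$ injects into de Rham cohomology for $p=1,2$. When $n=3$, the same statement for $p=3$ is Serre dual to \eqref{eq:onto} for $p=1$. Hence the spectral sequence degenerates.
\end{proof}

\subsection{Mirror pairs.}

Let $B$ be a compact simple affine $3$-manifold whose negative vertices are straight. By \cite[Theorem 8.2]{CBM}, the bundle $X(B_0)$, restricted to the complement of a thickening of $\Delta$, extends to a closed symplectic manifold $X$ with a Lagrangian fibration. This manifold is diffeomorphic to the total space of Gross' topological fibration $f$ \cite{TMS}. The latter is simple, that is, $R^pf_*\C=\iota_*\iota^*R^pf_*\C$.

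\begin{cor}\label{cor:mirror}
If $B$ is oriented, then $X$ has a complex SYZ mirror. More precisely, for any compact $K\subset B_0$ and small $\eps$, the dual torus bundle over $K$ extends to a compact complex threefold $\Xe$ with trivial canonical bundle, whose complex structure over $K$ is exponentially close to the semi-flat one. Moreover
\[
h^{p,q}(\Xe)=h^{3-p,3-q}(\Xe)=\dim H^q(B,R^{3-p}f_*\C),\qquad p=0,1 .
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:simple}, making the modification away from $K$, and then Theorem \ref{thm:main}. A regular fibre of $f$ is $T_b^*B_0/\Lambda_b$. Its second cohomology is $\Lambda_b$ by Poincar\'e duality. So $R^2f_*\C=\iota_*\Lambda\otimes\C$ and $R^3f_*\C=\C$. The first equality in the statement is Serre duality.
\end{proof}

We finish with a base for which the resulting manifold cannot belong to a projective degeneration.

\begin{ex}\label{ex:nonkahler}
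Let $S$ be the affine sphere with $24$ nodes described in \cite[\S3]{CBM}. The sheaf $\iota_*\Lambda$ on $S$ has no global sections and has Euler characteristic $-20$, so $H^1(S,\iota_*\Lambda)$ has rank at least $20$. The obstruction to lifting a class to a cocycle of affine functions lies in $H^2(S,\R)=\R$. It is rational, because the structure is defined over the rationals. So there is a cocycle of affine functions $(P_{ab})$, on a cover $\{N_a\}$, whose linear part has infinite order.

Glue the products $N_a\times\R/\Z$ by $w\mapsto w+P_{ab}$. This gives an affine structure with standard singularities on $B\cong S^2\times S^1$. A global section of $\iota_*\Lambda\otimes\C$ on $B$ is locally $c\,dw+m_a$, with $m_a$ pulled back from $S$. The cocycle $c\,dP_{ab}$ is then a coboundary, so $c=0$, and hence $m_a=0$. By Theorem \ref{thm:main},
\[
h^{1,0}(\Xe)=0,\qquad h^{0,1}(\Xe)=1 .
\]
Thus $\Xe$ is not K\"ahler, and is not even bimeromorphic to a K\"ahler manifold.
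\end{ex}

When $B$ has a polarized polyhedral decomposition, we expect $\Xe$ to be a deformation of a fibre of the family of Gross and Siebert. We have not proved this. It would also be interesting to know whether $X$ and $\Xe$ are homologically mirror when $\Xe$ is not K\"ahler.

\end{document}
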